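\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Xbar}{\overline{X}}
\newcommand{\Mtil}{\widetilde{M}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Uniqueness of hyperbolic Poincar\'e-Einstein metrics]{Renormalized volume and the uniqueness of hyperbolic Poincar\'e-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent We prove that the hyperbolic metric on a convex cocompact hyperbolic $4$-manifold is the only Poincar\'e-Einstein metric on that manifold with its conformal infinity. No symmetry, curvature bound or sign of the Yamabe constant is assumed, so the result applies when the conformal infinity is itself hyperbolic. It follows from a sharp inequality valid in every dimension $n+1\ge 4$: a convex cocompact hyperbolic manifold has the least renormalized volume among the Poincar\'e-Einstein fillings of its conformal infinity which map to it. The inequality also gives topological obstructions to filling. Finally, in every such dimension, we show that the hyperbolic manifold is the only one of these fillings if its limit set has dimension at most $n(n-2)/(n+2)$.
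\end{abstract}

\maketitle

\section{Introduction}

\noindent A \emph{Poincar\'e-Einstein} (PE) manifold is a conformally compact manifold $(M^{n+1},g)$ with $\Ric=-ng$. Its boundary at infinity inherits a conformal structure, and the central problem of the subject, in conformal geometry \cite{FG} as in the AdS/CFT correspondence, is to find all PE manifolds which fill a given conformal structure. Near a nondegenerate filling the problem is well understood \cite{GL, Lee}. Much less is known about metrics far from the known examples.

The most plentiful explicit examples are the convex cocompact quotients $X=\bH^{n+1}/\Gamma$ of hyperbolic space. Their conformal infinities may have other fillings. The Schwarzschild-AdS metrics fill certain products $\bS^1\times\bS^{n-1}$ \cite{HP}, and Dehn filling yields infinitely many fillings of some conformally flat boundaries \cite{Craig}. In these constructions the new Einstein metric comes with a new topology. It is natural to ask whether this is unavoidable.

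Bahuaud and Woolgar \cite{BW} ask in particular whether a compact, connected hyperbolic manifold can be the conformal infinity of a PE manifold whose curvature is not constant. They study the normalized Ricci flow
\begin{equation}\label{eq1.1}
\frac{\partial g}{\partial t}=-2\left(\Ric(g)+ng\right)=:-2E(g)\ ,
\end{equation}
which is used to search for such metrics numerically \cite{FW}, and prove that it carries a class of rotationally symmetric data to hyperbolic space. The flow preserves both the manifold and the conformal infinity. To know what it can converge to from large data, one must therefore know all the PE metrics on a fixed manifold with a fixed conformal infinity.

For the round sphere the only filling is hyperbolic space. This was proved for spin manifolds by Andersson and Dahl \cite{AD}, in low dimensions by Qing \cite{Qing}, and in general by Dutta and Javaheri \cite{DJ} and Li, Qing and Shi \cite{LQS}. Later work treats conformal classes near the round one \cite{CGQ}, the products $\bS^1\times\bS^{n-1}$ \cite{CYZ}, and Euclidean space \cite{MWYZ}. All of these boundaries have nonnegative scalar curvature. We settle the question for every convex cocompact hyperbolic $4$-manifold.

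\begin{theorem}[Uniqueness]\label{theorem1.1}
Let $(X,g_0)$ be a convex cocompact hyperbolic $4$-manifold. Every PE metric on $X$ with the same conformal infinity as $g_0$ is isometric to $g_0$.
\end{theorem}

Thus $g_0$ is, up to isometry, the only conformally compact stationary point of (\ref{eq1.1}) on $X$ with this conformal infinity. The theorem is the counterpart in infinite volume of the uniqueness theorem of Besson, Courtois and Gallot \cite{BCG} for Einstein metrics on closed hyperbolic $4$-manifolds, which was extended to finite volume in \cite{BCS}.

Theorem \ref{theorem1.1} is a consequence of a volume inequality which holds in all dimensions and allows the topology to vary. We say that a conformally compact manifold $(M,g)$ \emph{dominates} $X$ if there is a continuous map $f:\Mbar\to\Xbar$ of the compactifications which restricts to a conformal diffeomorphism $\partial M\to\partial X$. We call $g$ \emph{asymptotically Poincar\'e-Einstein} (APE) if $|E(g)|=O(x^n)$, where $x$ is a boundary defining function \cite{BMW}. Let $V$ denote the renormalized volume.

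\begin{theorem}[Volume comparison]\label{theorem1.2}
Let $(X,g_0)$ be a convex cocompact hyperbolic manifold of dimension $n+1\ge4$. Let $(M,g)$ be an APE manifold with $\Ric\ge-ng$ which dominates $X$. Then
\begin{equation}\label{eq1.2}
V(M,g)\ge V(X,g_0)\ .
\end{equation}
Equality holds if and only if $f|_{\partial M}$ extends to an isometry of $M$ onto $X$.
\end{theorem}

In dimension four the Gauss-Bonnet formula bounds $V$ from the other side. Write $\chi$ for the Euler characteristic, $\tau$ for the signature and $W$ for the Weyl tensor.

\begin{theorem}[Obstructions]\label{theorem1.3}
Let $(M,g)$ be a PE $4$-manifold which dominates a convex cocompact hyperbolic manifold $X$. Either $M$ is isometric to $X$, or
\begin{equation}\label{eq1.3}
\chi(M)-\chi(X)>\frac{1}{8\pi^2}\int_M|W|^2\,dv_g\ .
\end{equation}
In the latter case, if $M$ and $X$ are oriented and $f|_{\partial M}$ preserves orientation, then also
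\begin{equation}\label{eq1.4}
\chi(M)-\chi(X)>\frac32\,|\tau(M)-\tau(X)|\ .
\end{equation}
\end{theorem}

For example, if $X$ is oriented then neither $X\#\mathbb{CP}^2$ nor $X\#(\bS^1\times\bS^3)$ carries a PE metric with the conformal infinity of $X$. We also obtain a negative answer to the question of \cite{BW} on the manifolds where one would look first.

\begin{corollary}\label{corollary1.4}
Let $N$ be a compact hyperbolic $4$-manifold with nonempty totally geodesic boundary, or an interval bundle over a closed hyperbolic $3$-manifold. If the conformal infinity of a PE metric on the interior of $N$ contains a hyperbolic metric, then the PE metric has constant curvature.
\end{corollary}

\begin{proof}[Proof of Corollary]
The interior of $N$ carries a convex cocompact hyperbolic metric $g_0$ whose ends have the form $dt^2+\cosh^2t\;h$, with $h$ a hyperbolic metric on $\partial N$. Let $h'$ be the hyperbolic metric in the conformal infinity of the given PE metric. By Mostow rigidity, the identity of $\partial N$ is homotopic to an isometry from $h'$ to $h$. Spreading the homotopy over a collar gives a dominating map. Since the Euler characteristics agree, (\ref{eq1.3}) is impossible.
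\end{proof}

When the limit set of $\Gamma$ is not too large, we can prove uniqueness in every dimension, with no hypothesis on the topology beyond domination.

\begin{theorem}[Small limit sets]\label{theorem1.5}
Let $X$ and $(M,g)$ be as in Theorem \ref{theorem1.2}. If the limit set of $X$ has Hausdorff dimension
\begin{equation}\label{eq1.5}
\delta\le\frac{n(n-2)}{n+2}\ ,
\end{equation}
then $f|_{\partial M}$ extends to an isometry of $M$ onto $X$.
\end{theorem}

Condition (\ref{eq1.5}) holds whenever $\partial X$ has nonnegative Yamabe constant, since then $\delta\le(n-2)/2$ \cite{SY}. For instance, the fundamental group of a PE filling of a product of round spheres $\bS^1\times\bS^{n-1}$ is a quotient of $\pi_1(\bS^1)$ \cite{WY}. If it is infinite, the filling dominates a hyperbolic solid torus. Hence, for any radii, every filling with infinite fundamental group is hyperbolic.

\begin{remark}\label{remark1.6}
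Theorem \ref{theorem1.5} fails for $\delta=n-1$. By \cite{BHW} there are closed hyperbolic $(n+1)$-manifolds which retract onto an embedded, two-sided, totally geodesic hypersurface $Y$. Cutting along $Y$ and attaching two funnels gives a hyperbolic manifold which dominates $(Y\times\bR,\,dt^2+\cosh^2t\;g_Y)$ but is not isometric to it.
\end{remark}

We do not know whether Theorem \ref{theorem1.1} holds in dimensions above four when (\ref{eq1.5}) fails. Nor do we address fillings which do not dominate a hyperbolic one, or the convergence of (\ref{eq1.1}).

We prove Theorem \ref{theorem1.2} by the barycentre method of \cite{BCG, BCG2}, applied to measures which live on the domain of discontinuity of $\Gamma$ and are defined by the conformal infinity of $g$. The difficulty is that the volumes being compared are infinite. A displacement of the barycentre of order $x^n$ near infinity changes the answer by a finite amount, and at that order the barycentre depends on the geometry of all of $M$. The main observation is that the Bishop-Gromov inequality gives this nonlocal term a favourable sign, while the local term averages to zero. Theorem \ref{theorem1.5} combines the argument of \cite{DJ, LQS} with the idea, due to Schoen and Yau \cite{SY}, of passing to the domain of discontinuity and removing the limit set.

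In Section 2 we fix notation, compare the two metrics near infinity, and state the results that we quote. Section 3 introduces the measures and estimates them near infinity. Section 4 treats the barycentre map. In Section 5 we derive a differential inequality for the density of the measures. The theorems are proved in Section 6.

\subsection{Conventions} Throughout, $n\ge3$, and $M$ and $X$ are connected, although their boundaries need not be. We take $\Delta=\operatorname{div}\nabla$, and $|W|$ is the norm of $W$ as an endomorphism of $\Lambda^2$. Constants $C$, and those implied by $O(\cdot)$, may depend on $M$, $X$ and the chosen boundary metric.

\section{Conformally compact manifolds}

\subsection{Definitions} A metric $g$ on the interior $M$ of a compact manifold $\Mbar$ is \emph{conformally compact} if $\rho^2g$ extends to a smooth metric on $\Mbar$ for a boundary defining function $\rho$. (For Einstein $4$-manifolds with smooth conformal infinity, a $C^2$ extension suffices \cite{CDLS}.) If $g$ is APE, each metric $h$ in the conformal infinity determines a collar $(0,x_0]\times\partial M$ on which \cite{GL}
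\begin{equation}\label{eq2.1}
g=\frac{dx^2+h_x}{x^2}\ ,\qquad h_x\big|_{x=0}=h\ .
\end{equation}
We write $M_\epsilon$ for the complement of $\{x\le\epsilon\}$. The renormalized volume is the constant term in the expansion of $\Vol(M_\epsilon)$ as $\epsilon\to0$ \cite{Graham}. For even $n$ it depends on $h$, and we use the same $h$ on both sides of (\ref{eq1.2}).

Let $\Gamma$ be a discrete, torsion-free group of isometries of $\bH^{n+1}$ with limit set $\Lambda$ and nonempty domain of discontinuity $\Omega=\bS^n\setminus\Lambda$. The manifold $X=\bH^{n+1}/\Gamma$ is \emph{convex cocompact} if $\Xbar=(\bH^{n+1}\cup\Omega)/\Gamma$ is compact. If a metric (\ref{eq2.1}) has constant curvature, then $h_x$ equals
\begin{equation}\label{eq2.2}
h^0_x:=h-x^2P+\tfrac14x^4P^2\ ,
\end{equation}
where $P$ is the Schouten tensor of $h$ \cite[Chapter 7]{FG}.

\subsection{The two metrics near infinity} From now on $X$, $(M,g)$ and $f$ are as in Theorem \ref{theorem1.2}. We identify $\partial M$ with $\partial X$ by $f$, fix $h$, and use (\ref{eq2.1}) to identify collars of the two boundaries.

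\begin{lemma}\label{lemma2.1}
On the collar, $h_x=h^0_x+x^nT+O(x^{n+1})$, where $\tr_hT=0$.
\end{lemma}

\begin{proof}
Let $r=-\log x$. The level sets of $r$ have shape operator $S=I-\frac x2h_x^{-1}\partial_xh_x$. We have $\Ric(\partial_r,\partial_r)=-\partial_r\tr S-|S|^2$, and the tangential part of $\Ric$, as an endomorphism, is $x^2\Ric(h_x)-\partial_rS-(\tr S)S$. Suppose that $h_x-h_x^0=x^jA+O(x^{j+1})$ with $j\ge1$. Since $E(g_0)=0$, modulo $O(x^{j+1})$ we find
\begin{equation}\label{eq2.3}
E(\partial_r,\partial_r)=-\frac{j(j-2)}2x^j\tr A\ ,\qquad E^{\rm tan}=\frac j2x^j\big((n-j)A+(\tr A)I\big)\ .
\end{equation}
If $j<n$, the APE condition and the second formula give $A=0$. If $j=n$, the two formulas have opposite signs, so $E\ge0$ gives $\tr A=0$.
\end{proof}

In particular the two volume forms agree up to a factor $1+O(x^{n+1})$, and
\begin{equation}\label{eq2.4}
V(M,g)-V(X,g_0)=\lim_{\epsilon\to0}\big(\Vol_g(M_\epsilon)-\Vol_{g_0}(X_\epsilon)\big)\ .
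\end{equation}

Pull back the covering $\bH^{n+1}\cup\Omega\to\Xbar$ by $f$, and let $\Mtil$ be the interior of the result. It is a complete manifold on which $\Gamma$ acts by isometries, and its boundary at infinity is $\Omega$. The collar lifts to $(0,x_0]\times\Omega$, which we regard as a subset of both $\Mtil$ and $\bH^{n+1}$.

The manifold $\Mtil$ is connected. Indeed, let $\Gamma_0=f_*\pi_1(M)$. The lift of $f$ to $\Xbar_0=(\bH^{n+1}\cup\Omega)/\Gamma_0$ embeds $\partial M$ as a union of compact boundary components, which is null-homologous mod $2$. This forces $\Xbar_0$ to be compact with no other boundary components. The covering $\Xbar_0\to\Xbar$ then has one sheet, so $\Gamma_0=\Gamma$.

\subsection{Quoted results} We will use the following three facts.

\begin{theorem}[Anderson \cite{Anderson}]\label{theorem2.2}
A PE $4$-manifold satisfies
\begin{equation}\label{eq2.5}
\chi(M)=\frac{3}{4\pi^2}V(M,g)+\frac1{8\pi^2}\int_M|W|^2\,dv_g\ .
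\end{equation}
If $M$ is oriented, then $\tau(M)-\frac1{12\pi^2}\int_M(|W^+|^2-|W^-|^2)\,dv_g$ depends only on the oriented conformal infinity.
\end{theorem}

\begin{lemma}[Besson, Courtois and Gallot {\cite[Appendice B]{BCG}}]\label{lemma2.3}
Let $H$ be a positive definite symmetric matrix of size $n+1\ge3$ and trace $1$. Then
\begin{equation}\label{eq2.6}
\frac{(\det H)^{1/2}}{\det(I-H)}\le\left(\frac{\sqrt{n+1}}{n}\right)^{n+1},
\end{equation}
with equality only if $H=I/(n+1)$.
\end{lemma}

\begin{theorem}[Sullivan \cite{Sullivan}]\label{theorem2.4}
If $X$ is convex cocompact and $\Lambda$ has Hausdorff dimension $\delta$, then the $\rho$-neighbourhood of $\Lambda$ in $\bS^n$ has volume at most $C\rho^{n-\delta}$.
\end{theorem}

The last statement holds because the Patterson-Sullivan measure of a ball of radius $\rho$ centred on $\Lambda$ is comparable to $\rho^\delta$. It is trivial for elementary groups.

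\section{Visual measures}

\subsection{The total mass} Let $d$ be the distance in $\Mtil$. For $p\in\Mtil$ and $y\in\Omega$, set
\begin{equation}\label{eq3.1}
b^\epsilon_y(p):=d\big(p,(\epsilon,y)\big)+\log\epsilon\ ,\qquad b_y(p):=\lim_{\epsilon\to0}b^\epsilon_y(p)\ .
\end{equation}
The curves $y={\rm const}$ are geodesics with arclength parameter $-\log x$, so $b^\epsilon_y(p)$ does not increase as $\epsilon$ decreases. It is bounded below because $-\log x$, extended by a constant outside the collar, is $1$-Lipschitz. Hence the limit is finite, measurable in $y$, and $1$-Lipschitz in $p$. Define a measure on $\bS^n$, carried by $\Omega$, and its mass by
\begin{equation}\label{eq3.2}
d\nu_p(y):=\frac1{|\bS^n|}\left(2e^{-b_y(p)}\right)^n dv_h(y)\ ,\qquad m(p):=\nu_p(\bS^n)\ .
\end{equation}
Then $\gamma_*\nu_p=\nu_{\gamma p}$ for $\gamma\in\Gamma$.

For $p\in\bH^{n+1}$, let $\nu^0_p$ be the visual probability measure on $\bS^n$. In the upper half-space model, with $p$ at height $\epsilon$ above the origin,
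\begin{equation}\label{eq3.3}
d\nu_p^0=\frac1{|\bS^n|}\left(\frac{2\epsilon}{\epsilon^2+|y|^2}\right)^ndy\ .
\end{equation}
On $\Omega$ this agrees with (\ref{eq3.2}) when $b_y$ is replaced by the corresponding function $b^0_y$ for $g_0$.

\begin{lemma}\label{lemma3.1}
We have $0<m(p)\le1$. If $m(p)=1$ for some $p$, then $\Mtil$ is isometric to $\bH^{n+1}$.
\end{lemma}

\begin{proof}
Fix $\epsilon$ and a compact set $K\subset\Omega$. For $x\le\epsilon$ we have $d(p,(x,y))\le b^\epsilon_y(p)-\log x$. So the ball $B(p,R)$ contains all $(x,y)$ with $y\in K$ and $e^{b_y^\epsilon(p)-R}<x<\epsilon$. As $R\to\infty$, this gives
\begin{equation}\label{eq3.4}
\Vol B(p,R)\ge(1+o(1))\frac{e^{nR}}n\int_Ke^{-nb^\epsilon_y(p)}\,dv_h\ .
\end{equation}
A hyperbolic ball of radius $R$ has volume $v(R)=(1+o(1))|\bS^n|e^{nR}/(2^nn)$. Letting $\epsilon\to0$ and exhausting $\Omega$, we get $m(p)\le\lim_{R\to\infty}\Vol B(p,R)/v(R)$. Both claims now follow from the Bishop-Gromov theorem and its equality case.
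\end{proof}

\subsection{Behaviour near infinity} A point $p$ of the lifted collar carries both measures $\nu_p$ and $\nu_p^0$. Let $\xi_y$ be the initial vector of the unit speed hyperbolic ray from $p$ to $y\in\bS^n$, and let $N=-x\partial_x$ be the outward unit normal. Inner products below are taken with $g_0$, and $\Vert\cdot\Vert$ is the total variation norm.

\begin{proposition}\label{proposition3.2}
If $\epsilon:=x(p)$ is sufficiently small, then
\begin{equation}\label{eq3.5}
\Vert\nu_p-\nu_p^0\Vert\le C\epsilon^n|\log\epsilon|
\end{equation}
and
\begin{equation}\label{eq3.6}
\int\langle\xi_y,N\rangle\,d\nu_p(y)\ge-C\epsilon^{n+1}\ .
\end{equation}
\end{proposition}

\begin{proof}
Choose upper half-space coordinates $(z,y)$ on $\bH^{n+1}$ in which the normal geodesic through $p$ is the $z$-axis, with $z=x$ along it. Then $p=(\epsilon,0)$, and $h$ is Euclidean at $y=0$. Since $\Omega/\Gamma$ is compact, there is an $r_0>0$, independent of $p$, such that the region $z,|y|\le r_0$ lies in the lifted collar. There Lemma \ref{lemma2.1} gives, uniformly in $p$,
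\begin{equation}\label{eq3.7}
k:=g-g_0=z^{n-2}\,T_{ij}(0)\,dy^idy^j+k'\ ,\qquad|k'|_{g_0}\le Cz^n(z+|y|)\ .
\end{equation}

Let $r:=|y|\le r_0$, and let $\sigma$ be the unit speed hyperbolic ray from $p$ to $y$. It lies in the vertical plane through $y$, in the region where the height is at most $\max(\epsilon,r)$ and the horizontal distance from the axis is at most $r$. The height decays exponentially along $\sigma$ away from its highest point, so $\int_\sigma z^n\le C(\epsilon+r)^n$. By (\ref{eq3.7}),
\begin{equation}\label{eq3.8}
I(y):=\frac12\int_\sigma k(\dot\sigma,\dot\sigma)=a(\epsilon,r)\,T_{ij}(0)\frac{y^iy^j}{r^2}+O\big((\epsilon+r)^{n+1}\big)\ ,\qquad|a|\le C(\epsilon+r)^n\ .
\end{equation}
The ray $\sigma$ is asymptotic to the normal geodesic ending at $y$, and $|\dot\sigma|_g\le1+\frac12k(\dot\sigma,\dot\sigma)$. Using $\sigma$ as a test curve in (\ref{eq3.1}), we obtain $b_y(p)\le b^0_y(p)+I(y)$. Therefore
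\begin{equation}\label{eq3.9}
d\nu_p\ge\big(1-nI(y)\big)\,d\nu_p^0\qquad\text{on }\{r\le r_0\}\ .
\end{equation}
On the rest of the sphere we use only that $\nu_p\ge0$.

By (\ref{eq3.3}), (\ref{eq3.8}) and (\ref{eq3.9}), the positive part of $\nu_p^0-\nu_p$ has mass at most
\begin{equation}\label{eq3.10}
C\int_0^{r_0}\frac{\epsilon^n\,r^{n-1}}{(\epsilon+r)^{n}}\,dr+\nu_p^0\{r>r_0\}\le C\epsilon^n|\log\epsilon|\ .
\end{equation}
The negative part has no greater mass, because $m(p)\le1$. This proves (\ref{eq3.5}).

For (\ref{eq3.6}), consider the nonnegative function
\begin{equation}\label{eq3.11}
\psi(y):=1+\langle\xi_y,N\rangle=\frac{2\epsilon^2}{\epsilon^2+r^2}\ .
\end{equation}
We have $\int\psi\,d\nu^0_p=1$, and the region $r>r_0$ contributes $O(\epsilon^{n+2})$ to this integral. The measure $\psi\,d\nu_p^0$ is rotationally symmetric and $T(0)$ is trace-free, so the leading term of (\ref{eq3.8}) integrates to zero against it. Hence (\ref{eq3.9}) gives
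\begin{equation}\label{eq3.12}
\int\psi\,d\nu_p\ge1-C\epsilon^{n+2}-C\epsilon^{n+2}\int_0^{r_0}\frac{r^{n-1}}{(\epsilon+r)^{n+1}}\,dr\ge1-C\epsilon^{n+1}\ .
\end{equation}
The left side of (\ref{eq3.6}) equals $\int\psi\,d\nu_p-m(p)$, and $m(p)\le1$ by Lemma \ref{lemma3.1}.
\end{proof}

\section{The barycentre map}

\subsection{The Jacobian} For $y\in\bS^n$, let $B_y$ be the Busemann function of $\bH^{n+1}$ which decreases towards $y$ and vanishes at a fixed origin. It satisfies $|dB_y|=1$ and $\nabla dB_y=g_0-dB_y\otimes dB_y$. As $\nu_p$ has no atoms, the function
\begin{equation}\label{eq4.1}
\mathcal B_p(q):=\int B_y(q)\,d\nu_p(y)
\end{equation}
is proper and has positive definite Hessian \cite{DE, BCG2}. Let $F(p)$ be its minimum point. It is characterized by
\begin{equation}\label{eq4.2}
\int dB_y\big|_{F(p)}\,d\nu_p(y)=0\ .
\end{equation}
The map $F:\Mtil\to\bH^{n+1}$ is $\Gamma$-equivariant. The density of $\nu_p$ with respect to $\nu_{p'}$ lies between $e^{\pm n\,d(p,p')}$. So $m$ is locally Lipschitz and, by the implicit function theorem, so is $F$. The following computation is that of \cite{BCG2}.

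\begin{lemma}\label{lemma4.1}
We have $|\Jac F|\le1$ almost everywhere. At almost every point $p$ where equality holds, $dF$ is an isometry and $db_y=d(B_y\circ F)$ for almost every $y\in\Omega$.
\end{lemma}

\begin{proof}
By the theorems of Rademacher and Fubini, almost every $p$ is a point of differentiability of $F$ and of $b_y$ for almost every $y$. Fix such a point. Let $\alpha_y=\nabla B_y(F(p))$ and $\beta_y=\nabla b_y(p)$, and let $\mu=\nu_p/m(p)$. Define
\begin{equation}\label{eq4.3}
H=\int\alpha_y\otimes\alpha_y\,d\mu\ ,\qquad H'=\int\beta_y\otimes\beta_y\,d\mu\ ,\qquad A=\int\alpha_y\otimes\beta_y\,d\mu\ ,
\end{equation}
with $A$ regarded as a map from $T_p\Mtil$ to $T_{F(p)}\bH^{n+1}$. Then $H$ is positive definite, $\tr H=1$ and $\tr H'\le1$. Differentiating (\ref{eq4.2}), which is justified by dominated convergence, gives
\begin{equation}\label{eq4.4}
(I-H)\,dF=nA\ .
\end{equation}
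The Cauchy-Schwarz inequality gives $\langle Av,w\rangle^2\le\langle H'v,v\rangle\langle Hw,w\rangle$. Hence $(\det A)^2\le\det H\det H'$, and $\det H'\le(n+1)^{-(n+1)}$. By Lemma \ref{lemma2.3},
\begin{equation}\label{eq4.5}
|\Jac F|\le\left(\frac{n}{\sqrt{n+1}}\right)^{n+1}\frac{(\det H)^{1/2}}{\det(I-H)}\le1\ .
\end{equation}

If equality holds, then $H$ and $H'$ both equal $I/(n+1)$. In that case $dF=(n+1)A$ has operator norm at most $1$ and determinant $\pm1$, so it is an isometry. Finally,
\begin{equation}\label{eq4.6}
\int|\alpha_y-dF(\beta_y)|^2\,d\mu=2-2\langle A,dF\rangle=0\ ,
\end{equation}
which gives the last claim.
\end{proof}

\subsection{The barycentre near infinity} We denote the induced map $M\to X$ also by $F$. The next result says that $F$ does not move points inwards, up to an error too small to affect the renormalized volume.

\begin{proposition}\label{proposition4.2}
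The map $F:M\to X$ is surjective. If $\epsilon:=x(p)$ is sufficiently small, then $F(p)$ lies within hyperbolic distance $C\epsilon^n|\log\epsilon|$ of $p$, and
\begin{equation}\label{eq4.7}
x(F(p))\le\epsilon\,(1+C\epsilon^{n+1})\ .
\end{equation}
\end{proposition}

\begin{proof}
Lift $p$ to the cover and set $\kappa=\Vert\nu_p-\nu^0_p\Vert$. The function $\int B_y\,d\nu_p^0$ has a critical point at $p$, with Hessian $\frac n{n+1}g_0$. The derivatives of $B_y$ of each positive order are uniformly bounded. So the derivatives of $\mathcal B_p$ of orders one to three differ from those of this function by $O(\kappa)$. Moreover
\begin{equation}\label{eq4.8}
Z:=-\nabla\mathcal B_p(p)=\int\xi_y\,d\nu_p\ ,\qquad|Z|\le\kappa\ .
\end{equation}
By the inverse function theorem, for small $\kappa$ the unique critical point of $\mathcal B_p$ is
\begin{equation}\label{eq4.9}
F(p)=\exp_p\left(\frac{n+1}nZ+O(\kappa^2)\right)\ .
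\end{equation}
With (\ref{eq3.5}), this proves the distance bound. The function $-\log x$ has gradient $N$ and bounded Hessian, so
\begin{equation}\label{eq4.10}
-\log x(F(p))=-\log\epsilon+\frac{n+1}n\langle Z,N\rangle+O(\kappa^2)\ .
\end{equation}
Now $\langle Z,N\rangle\ge-C\epsilon^{n+1}$ by (\ref{eq3.6}), and $\kappa^2\le C\epsilon^{n+1}$ by (\ref{eq3.5}). This proves (\ref{eq4.7}).

By the distance bound, $F$ is proper, and is properly homotopic to a map which equals the identity on a smaller collar. Under that map, points sufficiently near $\partial X$ have exactly one preimage. So $F$ has degree one mod $2$, and is surjective.
\end{proof}

\section{A differential inequality at infinity}

\noindent This section is needed only for Theorem \ref{theorem1.5}. Fix $p\in\Mtil$ outside the lifted collar. Set
\begin{equation}\label{eq5.1}
s:=\frac{n-2}2\ ,\qquad q:=\frac{2n}{n-2}\ ,\qquad u(y):=\left(2e^{-b_y(p)}\right)^s\ ,
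\end{equation}
so that $d\nu_p=u^q\,dv_h/|\bS^n|$. Let $L_h=-\Delta_h+s\tr_hP$ be the conformal Laplacian of $h$. We first estimate the rate of convergence in (\ref{eq3.1}), shrinking $x_0$ if necessary.

\begin{lemma}\label{lemma5.1}
We have $0\le b^x_y(p)-b_y(p)\le Cx^2$.
\end{lemma}

\begin{proof}
Let $r=-\log x$. By Lemma \ref{lemma2.1}, the shape operator of its level sets is $S=I+O(x^2)$. Consider a unit speed minimizing geodesic from $p$ to a point of the collar, after the last time it crosses $x=x_0$. At that time $\dot r\ge0$. With $a:=1-\dot r^2$ we have $\ddot r\ge(1-Cx^2)a\ge0$. So $\dot r$ stays nonnegative, and $\dot a\le-2(1-Cx^2)a\dot r$. Integration gives $a\le Cx^2$.

It follows that $1-Cx^2\le\partial_r\,d(p,\cdot)\le1$ wherever $d(p,\cdot)$ is differentiable in the collar. We integrate this along almost every normal geodesic, and extend the result to all of them by continuity.
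\end{proof}

\begin{proposition}\label{proposition5.2}
The function $u$ is continuous on $\Omega$ and satisfies, in the sense of distributions,
\begin{equation}\label{eq5.2}
L_hu\le s(s+1)\,u^{q-1}\ .
\end{equation}
\end{proposition}

\begin{proof}
Continuity follows from Lemma \ref{lemma5.1}. Let $w=\cosh d(p,\cdot)$. Then $|\nabla w|^2=w^2-1$ almost everywhere, and $\Delta w\le(n+1)w$ in the sense of distributions by Laplacian comparison. So $U:=w^{-s}$ satisfies
\begin{equation}\label{eq5.3}
\Delta U+s(n-s)U+s(s+1)U^{q-1}\ge0\ .
\end{equation}
By Lemma \ref{lemma5.1}, $U=x^s(u+O(x^2))$ over compact subsets of $\Omega$.

Let $0\le\phi\in C_c^\infty(\Omega)$. Let $\zeta(x)\ge0$ be supported in $[\epsilon,x_0]$ and equal to $1$ on $[2\epsilon,x_0/2]$, with $|\zeta^{(j)}|\le Cx^{-j}$ for $j\le2$. We test (\ref{eq5.3}) against $\Phi=x^s\zeta\phi$. Since $h_x=h-x^2P+O(x^3)$, we have
\begin{equation}\label{eq5.4}
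\Delta\Phi+s(n-s)\Phi=x^{s+2}\Big[-\zeta L_h\phi+x\,(\zeta'/x)'\phi+O\big(x+x|\zeta'|\big)\Big]\ .
\end{equation}
Also $dv_g=x^{-n-1}(1+O(x^2))\,dx\,dv_h$ and $2s+2=n$. So the bracket in (\ref{eq5.4}) is integrated against $(u+O(x^2))\,x^{-1}dx\,dv_h$.

The last term in the bracket contributes $O(1)$ as $\epsilon\to0$. So does the middle term, because $\int(\zeta'/x)'\,dx=0$ and $\int x^2|(\zeta'/x)'|\,dx\le C$. We are left with
\begin{equation}\label{eq5.5}
|\log\epsilon|\int_\Omega\big(-uL_h\phi+s(s+1)u^{q-1}\phi\big)\,dv_h+O(1)\ge0\ .
\end{equation}
Divide by $|\log\epsilon|$ and let $\epsilon\to0$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{theorem1.2}}

\begin{proof}
Let $\epsilon$ be small and $\epsilon'=\epsilon(1+C\epsilon^{n+1})$. By Proposition \ref{proposition4.2}, $F$ is surjective and maps $\{x\le\epsilon\}$ into $\{x\le\epsilon'\}$. Hence $F(M_\epsilon)$ contains $X_{\epsilon'}$. The shell $X_\epsilon\setminus X_{\epsilon'}$ has volume $O(\epsilon)$, so the area formula gives
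\begin{equation}\label{eq6.1}
\int_{M_\epsilon}|\Jac F|\,dv_g\ge\Vol_{g_0}(X_{\epsilon'})\ge\Vol_{g_0}(X_\epsilon)-C\epsilon\ .
\end{equation}
Letting $\epsilon\to0$ and using (\ref{eq2.4}) and Lemma \ref{lemma4.1}, we obtain
\begin{equation}\label{eq6.2}
V(M,g)-V(X,g_0)\ge\int_M\big(1-|\Jac F|\big)\,dv_g\ge0\ .
\end{equation}

Suppose that equality holds in (\ref{eq1.2}). Then $|\Jac F|=1$ almost everywhere. By Lemma \ref{lemma4.1} and (\ref{eq4.2}), almost everywhere on $\Mtil$ we have
\begin{equation}\label{eq6.3}
dm=-n\int db_y\,d\nu_p=-n\left(\int dB_y\big|_{F(p)}\,d\nu_p\right)\circ dF=0\ .
\end{equation}
So $m$ is constant, and the constant is $1$ by (\ref{eq3.5}). By Lemma \ref{lemma3.1}, $\Mtil$ is isometric to $\bH^{n+1}$. In particular each $b_y$, being a Busemann function of $\Mtil$, is smooth.

For almost every $y\in\Omega$, Lemma \ref{lemma4.1} shows that $B_y\circ F-b_y$ is constant. The functions $e^{B_y}$ for these $y$ span the linear coordinate functions of the hyperboloid model. Hence $F$ is smooth, and $dF$ is an isometry at every point. Thus $F:\Mtil\to\bH^{n+1}$ is an equivariant isometry, and descends to an isometry $M\to X$. By Proposition \ref{proposition4.2} it extends $f|_{\partial M}$. Conversely, such an isometry preserves $x$, and so gives equality in (\ref{eq1.2}).
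\end{proof}

\subsection{Proofs of Theorems \ref{theorem1.1} and \ref{theorem1.3}}

\begin{proof}
Apply (\ref{eq2.5}) to $M$ and to $X$ and subtract:
\begin{equation}\label{eq6.4}
\chi(M)-\chi(X)=\frac3{4\pi^2}\big(V(M,g)-V(X,g_0)\big)+\frac1{8\pi^2}\int_M|W|^2\,dv_g\ .
\end{equation}
By Theorem \ref{theorem1.2}, the first term on the right is positive unless $M$ is isometric to $X$. This proves (\ref{eq1.3}). In the oriented case, Theorem \ref{theorem2.2} gives $12\pi^2|\tau(M)-\tau(X)|\le\int_M|W|^2\,dv_g$, and (\ref{eq1.4}) follows.

For Theorem \ref{theorem1.1}, take $M=X$ and let $f$ be the identity. Then the left side of (\ref{eq1.3}) vanishes, so $g$ is isometric to $g_0$.
\end{proof}

\subsection{Proof of Theorem \ref{theorem1.5}}

\begin{proof}
We use the notation of Section 5. Define $\hat u$ on $\Omega$ by requiring that $\hat u^{4/(n-2)}$ times the round metric equal $u^{4/(n-2)}h$. Let $L=-\Delta+s(s+1)$ be the conformal Laplacian of $\bS^n$, and take norms with respect to the round probability measure. By Theorem \ref{theorem2.4}, $\Lambda$ has measure zero. By conformal covariance, Proposition \ref{proposition5.2} and Lemma \ref{lemma3.1},
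\begin{equation}\label{eq6.5}
L\hat u\le s(s+1)\hat u^{q-1}\quad\text{on }\Omega\ ,\qquad\Vert\hat u\Vert_q^q=m(p)\le1\ .
\end{equation}

We claim that the first inequality holds on all of $\bS^n$. Let $\Lambda_\rho$ be the $\rho$-neighbourhood of $\Lambda$. Choose $0\le\zeta_\rho\le1$, vanishing near $\Lambda$ and equal to $1$ outside $\Lambda_\rho$, with $|\nabla^j\zeta_\rho|\le C\rho^{-j}$ for $j\le2$. For $0\le\phi\in C^\infty(\bS^n)$, H\"older's inequality and Theorem \ref{theorem2.4} give
\begin{equation}\label{eq6.6}
\int\hat u\,\big|L(\zeta_\rho\phi)-\zeta_\rho L\phi\big|\le C(\phi)\,\Vert\hat u\Vert_{L^q(\Lambda_\rho)}\;\rho^{\frac{(n-\delta)(n+2)}{2n}-2}\ .
\end{equation}
Condition (\ref{eq1.5}) says exactly that the exponent of $\rho$ is nonnegative, and the norm tends to zero with $\rho$. Testing (\ref{eq6.5}) against $\zeta_\rho\phi$ and letting $\rho\to0$ proves the claim.

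Since $L^{-1}$ has a positive kernel, $\hat u\le s(s+1)L^{-1}(\hat u^{q-1})$. The sharp Sobolev inequality on the sphere reads $s(s+1)\Vert v\Vert_q^2\le\int vLv$. By duality, $s(s+1)\Vert L^{-1}v\Vert_q\le\Vert v\Vert_{q/(q-1)}$. Hence
\begin{equation}\label{eq6.7}
0<\Vert\hat u\Vert_q\le\Vert\hat u\Vert_q^{q-1}\ ,
\end{equation}
and so $m(p)\ge1$. By Lemma \ref{lemma3.1}, $\Mtil$ is isometric to $\bH^{n+1}$.

It follows from (\ref{eq2.2}) that $g=g_0$ on the collar. As $\delta<n-1$, the set $\Omega$ is connected, and so is the lifted collar. Its identification with a subset of $\bH^{n+1}$ therefore extends to an isometry $\Mtil\to\bH^{n+1}$. This isometry is equivariant on an open set, hence everywhere, and it descends to the required isometry $M\to X$.
\end{proof}

\end{document}
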